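\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sd}{\,\triangle\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{The Exact Regularity Class in Massari's Theorem\\ and the Critical Case $p=n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For $n<p<\infty$, we prove that the regular boundaries with variational mean curvature in $L^p$ are, locally, exactly the graphs of class $W^{2-\frac2{p+1},\,p+1}$. This follows from a description of $L^p$ curvature in terms of the excess, which also covers $1<p\le n$. For $p=n$ we obtain, in every dimension, the bi-Lipschitz regularity conjectured by De Giorgi.
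\end{abstract}

\tableofcontents

\section{Introduction}

A set $E\subseteq\R^n$, $n\ge2$, has variational mean curvature $H$ in an open set $U$ if it minimizes Massari's functional
\[
  \mathcal F_H^U(F):=P(F,U)-\int_{F\cap U}H\dd x
\]
under compactly supported perturbations. We ask which boundaries occur in this way with $H\in L^p(U)$.

For $p>n$, Massari \cite{Ma74,Ma75} showed that $\partial E$ is of class $C^{1,\alpha}$, $\alpha=\frac14(1-\frac np)$, outside a closed set of dimension at most $n-8$. Tamanini's theory \cite{Ta82,Ta84} doubles this exponent. Schmidt and Sch\"utt \cite{SS1} reached every exponent below
\[
  \alpha_{\rm opt}:=\frac{p-n}{p+1}
\]
and excluded all larger ones, and in \cite{SS2} they reached $\alpha_{\rm opt}$ itself. The H\"older exponent is therefore settled. However, a $C^{1,\alpha_{\rm opt}}$ boundary need not have any curvature in $L^p$, so these results capture only part of what the hypothesis says.

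Here we replace the conclusion of Massari's theorem by one that is equivalent to its hypothesis. Theorem \ref{thm:main} states that, for $n<p<\infty$ and near any point of the reduced boundary,
\begin{equation}\label{eq:intro1}
  E\text{ has a curvature in }L^p
  \quad\Longleftrightarrow\quad
  E\text{ is a subgraph of class }W^{2-\frac2{p+1},\,p+1}.
\end{equation}
Thus the normal has $\frac{p-1}{p+1}$ derivatives in $L^{p+1}$, whatever the dimension. The exponent $\alpha_{\rm opt}$ is what remains after Morrey's embedding in $n-1$ variables.

The equivalence \eqref{eq:intro1} is a case of a statement about arbitrary sets of finite perimeter and all $p\in(1,\infty)$. With De Giorgi's excess $\Exc(E,B):=|D\one_E|(B)-|D\one_E(B)|$, Theorem \ref{thm:char} gives
\begin{equation}\label{eq:intro2}
  \inf_H\int_{\R^n}|H|^p\dd x\;\simeq\;
  \int_{\R^n}\int_0^\infty\bigg(\frac{\Exc(E,B_r(x))}{r^{n+1}}\bigg)^{\frac{p+1}2}\dd r\dd x
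  \qquad\text{if }\min\{n,p\}<8,
\end{equation}
where $H$ runs through the curvatures of $E$ in $\R^n$. The inequality $\lesssim$ needs no restriction on $n$ and $p$. There is also a local version, for which the restriction is sharp because of the Simons cone.

In the critical case $p=n$, Massari's theorem fails, as shown by the spiral of Gonzalez, Massari, and Tamanini \cite{GMT}. De Giorgi conjectured that $\partial E$ still has local bi-Lipschitz parametrizations, away from a singular set if $n\ge8$; see \cite{Pa,AP}. Paolini \cite{Pa} and Ambrosio and Paolini \cite{AP} obtained bi-H\"older parametrizations with every exponent below $1$, and \cite{AP} contains the bi-Lipschitz statement for $n=2$. Theorem \ref{thm:DG} proves the conjecture for all $n$. In fact, $\partial E$ is locally flattened by a map of the ambient space whose bi-Lipschitz constant is arbitrarily close to $1$.

Let us describe the methods and their sources. The inequality $\gtrsim$ in \eqref{eq:intro2} comes from a variant of the excess decay lemma of De Giorgi and Tamanini \cite{Ta84}. Its error term sees only the part of $|H|$ above a level adapted to the ball, and this makes the errors integrable over all centers and radii at once. We prove the lemma by a penalization in the spirit of \cite{CL}. For the inequality $\lesssim$ we estimate the penalized problems which also underlie Barozzi's optimal curvature \cite{Ba}. We use Lipschitz approximations of the normal for this, as in real interpolation, and then find $H$ by duality. The use of extended normals to produce curvatures is classical; see \cite{GMT,SS1}. Curvatures of general $C^{1,\alpha}$ domains are the subject of the recent preprint \cite{SS3}. Its text was not available to us, and we claim no priority for the consequences of our results in that class (Remark \ref{rem:holder}).

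For $p=n$, the classical bi-Lipschitz criteria of Toro \cite{To95} and David and Toro \cite{DT} do not apply. They require the flatness to be square summable over the scales at every point, and this can fail (Remark \ref{rem:critical}). We show instead that it suffices to bound the flatness by any positive power of a small superadditive set function. For two-dimensional surfaces, bi-Lipschitz theorems under the smallness of a curvature measure are known from \cite{To94,MS,BL}. Our proof is a Reifenberg-type construction in which each step is corrected to be an infinitesimal isometry where the set function is most concentrated. The bookkeeping resembles the heavy-path decomposition of a tree.

\section{Preliminaries}

\subsection{General notation and overall assumptions}

We fix $n\ge2$ and $1<p<\infty$, and we put $q:=p+1$ and $p':=\frac p{p-1}$. Positive constants $c,C$ may change from line to line and depend only on $n$ and $p$, unless we say otherwise. Open balls are denoted by $B_r(x)$ in $\R^n$ and by $B'_r(y)$ in $\R^{n-1}$, and the center $0$ is omitted. We write $x=(\bar x,x_n)$, and $|\cdot|$ is the Lebesgue measure in any dimension.

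The sets $U,W\subseteq\R^n$ are open, and $E$ has locally finite perimeter in $U$. We write $D\one_E=-\nu_E\mu_E$ with $\mu_E=P(E,\cdot)$, and $\partial^*E$ is the reduced boundary. Sets are represented by their points of density $1$, so that $\partial E\cap U$ is the support of $\mu_E$ in $U$.

\subsection{The excess}

The excess can be written as
\begin{equation}\label{eq:exc}
  \Exc(E,B)=\min_{|\omega|=1}\int_B(1-\omega\cdot\nu_E)\dd\mu_E
  =\frac12\min_{|\omega|=1}\int_B|\nu_E-\omega|^2\dd\mu_E ,
\end{equation}
and we call a minimizing $\omega$ an optimal direction for $B$. We define
\[
  \kappa_E(x,r):=\bigg(\frac{\Exc(E,B_r(x))}{r^{n+1}}\bigg)^{\frac12},\qquad
  \X_p(E,U):=\iint_{\{(x,r)\,:\,B_r(x)\subseteq U\}}\kappa_E(x,r)^q\dd x\dd r ,
\]
and we usually drop the index $E$. The quantity $\kappa$ scales like a curvature. By \eqref{eq:exc} the excess increases with $B$, whence
\begin{equation}\label{eq:mono}
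  \kappa(y,s)\le(r/s)^{\frac{n+1}2}\kappa(x,r)\qquad\text{if }B_s(y)\subseteq B_r(x).
\end{equation}
Comparing $B_r(x)$ with the larger balls $B_s(y)$, $(y,s)\in B_r(x)\times(2r,3r)$, we get
\begin{equation}\label{eq:point}
  r^{n+1}\kappa(x,r)^q\le C\X_p(E,B_{4r}(x)).
\end{equation}
Moreover, the divergence theorem gives $|D\one_E(B_r(x))|\le Cr^{n-1}$, so that
\begin{equation}\label{eq:upper}
  \mu(B_r(x))\le\Exc(E,B_r(x))+Cr^{n-1}.
\end{equation}
The next lemma will stand in for lower density bounds, which general sets do not have.

\begin{lemma}[Small perimeter is controlled by the excess]\label{lem:dich}
There are $c_1,C_1>0$ such that, for $B_{2r}(x)\Subset U$,
\[
  \mu(B_{2r}(x))<c_1r^{n-1}\quad\Longrightarrow\quad\mu(B_r(x))\le C_1\Exc(E,B_{2r}(x)).
\]
\end{lemma}

\begin{proof}
Let $x=0$, $r=1$, $e:=\Exc(E,B_2)$, and $v(t):=|E\cap B_t|$. By the relative isoperimetric inequality we may assume $v(2)\le Cc_1^{n/(n-1)}$, after passing to the complement if necessary. For a.e.\ $t<2$ we have $|D\one_E(B_t)|\le v'(t)$. Together with the isoperimetric inequality for $E\cap B_t$, this gives
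\[
  \mu(B_t)\le e+v'(t),\qquad v(t)^{\frac{n-1}n}\le C_2\big(e+2v'(t)\big).
\]
If $v(\frac32)^{(n-1)/n}>2C_2e$, then $(v^{1/n})'\ge c$ a.e.\ on $(\frac32,2)$, which is impossible for small $c_1$. Hence $v(\frac32)\le Cv(\frac32)^{(n-1)/n}\le Ce$. It remains to integrate the first inequality over $(1,\frac32)$.
\end{proof}

\subsection{Variational mean curvatures}

We call $H\in L^1_{\rm loc}(U)$ a (variational mean) \textbf{curvature} of $E$ in $U$ if
\[
  P(E,W)-P(F,W)\le\int_WH(\one_E-\one_F)\dd x\qquad\text{whenever }E\sd F\Subset W\Subset U.
\]
For $H\in L^1(U)$ and $P(E,U)<\infty$, this is the local notion used in \cite{SS1}. If $H=0$, we call $E$ a perimeter minimizer in $U$.

Let $H\in L^p(U)$ be a curvature of $E$. For $B=B_r(x)\subseteq U$, we define $\Lambda(x,r)$ as the unique number $\Lambda\ge0$ with
\[
  \int_B(|H|-\Lambda)_+\dd y=\Lambda^2r^{n+1}.
\]
It also scales like a curvature, and the definition shows that \eqref{eq:mono} holds with $\Lambda$ in place of $\kappa$. Since $|H|\le\Lambda+(|H|-\Lambda)_+$, we have
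\begin{equation}\label{eq:almost}
  P(E,B)\le P(F,B)+\Lambda|E\sd F|+\Lambda^2r^{n+1}\qquad\text{for }E\sd F\Subset B.
\end{equation}
Comparison with $E\setminus B_t(x)$, $t\nearrow r$, yields
\begin{equation}\label{eq:mass}
  \mu(B)\le Cr^{n-1}+\int_B|H|\dd y,\qquad\text{hence}\qquad
  \kappa(x,r)\le C\big(r^{-1}+\Lambda(x,r)\big).
\end{equation}

\begin{lemma}[Integrability of the truncation level]\label{lem:Lambda}
We have
\[
  \big(r\Lambda(x,r)\big)^q\le r^{p-n}\int_{B_r(x)}|H|^p\dd y,\qquad
  \iint_{\{B_r(x)\subseteq U\}}\Lambda^q\dd x\dd r\le C\int_U|H|^p\dd x.
\]
\end{lemma}

\begin{proof}
The first estimate follows from $(|H|-\Lambda)_+\le\Lambda^{1-p}|H|^p$. For the second, fix $\lambda>0$. A ball with $\Lambda(x,r)>\lambda$ satisfies $\lambda^2r^{n+1}<\int_{B_r(x)}(|H|-\lambda)_+$. In particular, these balls have bounded radii. By Vitali's lemma there are disjoint ones $B_{r_i}(x_i)$ such that each of the others lies in some $B_{5r_i}(x_i)$. Therefore
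\[
  |\{(x,r):\Lambda(x,r)>\lambda\}|\le C\sum_ir_i^{n+1}\le C\lambda^{-2}\int_U(|H|-\lambda)_+\dd x.
\]
We multiply by $q\lambda^p$ and integrate, using $\int_0^\infty\lambda^{p-2}(h-\lambda)_+\dd\lambda=\frac{h^p}{p(p-1)}$.
\end{proof}

\subsection{Regularity theorems}

We rely on three classical results. The first is from \cite{Ma75} and includes the case $H=0$.

\begin{theo}[Massari's theorem]\label{thm:massari}
Let $E$ have a curvature in $L^p(U)$, $p>n$. Near each point of $\partial^*E\cap U$, the set $E$ is a rotated $C^1$ subgraph. The relatively closed set $(\partial E\setminus\partial^*E)\cap U$ is empty if $n\le7$, and it is $\mathcal H^t$-null for all $t>n-8$ if $n\ge8$.
\end{theo}

The second is the small-excess regularity theorem for almost-minimizers \cite{Ta82,Ta84}.

\begin{theo}[Small-excess regularity]\label{thm:eps}
For every $M>0$ there are $\eps,\rho\in(0,\frac14)$ and $C$, depending on $n$ and $M$, with the following property. Let $y\in\partial A$, and suppose that $P(A,B_t(z))\le P(F,B_t(z))+Mt^n$ whenever $A\sd F\Subset B_t(z)\subseteq B_{1/2}(y)$. If $\int_{B_{1/2}(y)}|\nu_A-e_n|^2\dd\mu_A\le\eps$, then in $B'_\rho(\bar y)\times(y_n-\rho,y_n+\rho)$ the set $A$ is the subgraph of a function $u$ with $|\nabla u|\le\frac12$ and $\|\nabla u\|_{C^{0,1/4}}\le C$.
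\end{theo}

The third is the compactness theorem given by the usual cut-and-paste argument; see \cite[Chapter 9]{Gi} and \cite{Ta84}.

\begin{theo}[Compactness]\label{thm:cpt}
Let $E_j$ have finite perimeter in a ball $B$, with $P(E_j,B)\le P(F,B)+\eta_j$ whenever $E_j\sd F\Subset B$, where $\eta_j\to0$. Then a subsequence converges in $L^1(B)$ to a perimeter minimizer $A$ in $B$, and $\mu_{E_j}\to\mu_A$ locally weakly$^*$ in $B$.
\end{theo}

In this situation $\kappa_{E_j}(x,r)\to\kappa_A(x,r)$ if $B_r(x)\Subset B$ and $\mu_A(\partial B_r(x))=0$. With \eqref{eq:mono} it follows that
\begin{equation}\label{eq:usc}
  \limsup_j\kappa_{E_j}(x_j,r)\le C\kappa_A(x,2r)\qquad\text{if }x_j\to x,\ B_{2r}(x)\subseteq B.
\end{equation}

\section{Optimal Sobolev regularity}

\subsection{Preparatory lemmas}

We fix $\gamma:=1-\frac1{2q}$. In the first lemma, the center $x$ need not belong to $\partial E$.

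\begin{lemma}[Excess decay]\label{lem:decay}
There are $\eps_0,\theta_0\in(0,\frac18)$ with the following property. If $E$ has a curvature in $L^p(B_r(x))$ and $r\kappa(x,r)\le\eps_0$, then
\[
  \kappa(x,\theta r)\le C\theta^{\gamma-1}\kappa(x,r)+C\theta^{-\frac{n+2}2}\Lambda(x,r)
  \qquad\text{for all }\theta\in(0,\theta_0].
\]
\end{lemma}

\begin{proof}
Let $x=0$, $r=1$, and $\lambda:=\Lambda(0,1)$. For $\lambda\ge1$ the claim follows from \eqref{eq:mono}, so let $\lambda<1$.

\emph{Step 1. A comparison set.}
Choose $\phi\in C_c^\infty(B_{2\theta};[0,1])$ with $\phi=1$ on $B_\theta$ and $|\nabla\phi|\le2/\theta$, and put
\[
  N(F):=\min_{|\omega|=1}\int\phi\,(1-\omega\cdot\nu_F)\dd\mu_F=\int\phi\dd\mu_F-\Big|\int_F\nabla\phi\dd x\Big|.
\]
Then $\Exc(F,B_\theta)\le N(F)\le\Exc(F,B_{2\theta})$. With the weight $a:=1-\theta\phi$, consider
\begin{align*}
  G(F)&:=P(F,B_1)-\theta N(F)+\lambda|E\sd F|\\
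  &\phantom{:}=\int_{B_1}a\dd\mu_F+\theta\Big|\int_F\nabla\phi\dd x\Big|+\lambda|E\sd F|.
\end{align*}
By the direct method, $G$ has a minimizer $A$ among the sets which agree with $E$ outside $B_{3/4}$. From $G(A)\le G(E)$ and \eqref{eq:almost} we obtain
\begin{equation}\label{eq:NE}
  N(E)\le N(A)+\lambda^2/\theta.
\end{equation}
The inequality $G(A)\le G(E)$ also gives $P(A,B_1)-P(E,B_1)\le\theta\Exc(A,B_1)$. Since $D\one_A(B_1)=D\one_E(B_1)$, we conclude that $\Exc(A,B_1)\le2\kappa(0,1)^2$.

\emph{Step 2. Regularity of $A$.}
We have $\frac12\le a\le1$ and $|\nabla a|\le2$, and the last two terms of $G$ are together $3$-Lipschitz in $L^1$. For $B_t(z)\subseteq B_{3/4}$, comparison with $A\setminus B_t(z)$ therefore gives $P(A,B_t(z))\le Ct^{n-1}$. Freezing $a$ at $z$, we see that $A$ is an almost-minimizer as in Theorem \ref{thm:eps}, with $M=M(n)$.

If $\partial A$ does not meet $\{\phi>0\}$, then $N(A)=0$, and \eqref{eq:NE} proves the lemma. Otherwise take $y\in\partial A\cap\{\phi>0\}$, and rotate so that $e_n$ is an optimal direction of $A$ for $B_1$. For small $\eps_0$, Theorem \ref{thm:eps} represents $A$ as the subgraph of a function $u$ on $B'_\rho(\bar y)$, and $\|\nabla u\|_{L^2}\le C\kappa(0,1)$. We require $8\theta_0\le\rho$, so that $B_{2\theta}\subseteq B_{\rho/2}(y)$.

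\emph{Step 3. The first variation.}
Let $O$ be the oscillation of $\nu_A$ on $\partial A\cap B_{2\theta}$. The vector $\int_A\nabla\phi\dd x=\int\phi\,\nu_A\dd\mu_A$ has positive last component. Its direction $\omega$ satisfies $|\nu_A-\omega|\le2O$ on $\partial A\cap B_{2\theta}$. Under a variation $u+t\eta$, the first two terms of $G$ are differentiable at $t=0$, and the third changes by at most $\lambda|t|\|\eta\|_{L^1}$. For the distribution $h:=-\dive\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)$ this gives
\[
  \big|ah-\theta\nabla\phi\cdot(\nu_A-\omega)\big|\le\lambda,
\]
where $a$, $\nabla\phi$, and $\nu_A$ are evaluated on the graph. Hence $\|h\|_{L^\infty}\le2\lambda+8O$.

By difference quotients, $u\in W^{2,2}_{\rm loc}$. Thus $u$ solves a uniformly elliptic equation $a^{ij}\partial_{ij}u=-h$ whose coefficients have controlled $C^{0,1/4}$ norm. Interior $W^{2,t}$ regularity for large $t$ \cite[Chapter 9]{GT} yields
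\[
  [\nabla u]_{C^{0,\gamma}(B'_{\rho/2}(\bar y))}\le C\big(\|\nabla u\|_{L^2}+\|h\|_{L^\infty}\big),
  \quad\text{so}\quad O\le C\theta^\gamma\big(\kappa(0,1)+\lambda+O\big).
\]
For small $\theta_0$ we absorb $O$ and get $N(A)\le C\theta^{n-1}O^2\le C\theta^{n-1+2\gamma}(\kappa(0,1)+\lambda)^2$. Since $\theta^{n+1}\kappa(0,\theta)^2\le N(E)$, the claim follows from \eqref{eq:NE}.
\end{proof}

We define the regular set by
\[
  \Reg E:=\Big\{x\in\partial E\cap U:\ \liminf_{r\searrow0}r\kappa(x,r)=0\Big\}.
\]
It contains $\partial^*E\cap U$, by the basic properties of the reduced boundary.

\begin{lemma}[Small excess persists for $p\ge n$]\label{lem:persist}
Let $p\ge n$. There is $\eps_1>0$, and for each curvature $H\in L^p(U)$ of $E$ there is $t_0>0$, such that the following holds. If $t\le t_0$, $B_{2t}(x_0)\subseteq U$, and $t\kappa(x_0,2t)\le\eps_1$, then $r\kappa(x,r)\to0$ as $r\searrow0$, uniformly in $x\in B_t(x_0)$. In particular, $\Reg E$ is relatively open in $\partial E\cap U$.
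\end{lemma}

\begin{proof}
By Lemma \ref{lem:Lambda}, $r\Lambda(x,r)\to0$ uniformly in $x$ as $r\searrow 0$. For a fixed small $\theta$, Lemma \ref{lem:decay} shows that $a_k:=\theta^kt\,\kappa(x,\theta^kt)$ satisfies $a_{k+1}\le\frac12a_k+\eta_k$ as long as $a_k\le\eps_0$. Here $\eta_k\to0$ is independent of $x$, and $\eta_k\le\eps_0/2$ if $t_0$ is small. By \eqref{eq:mono}, $a_0\le\eps_0$ if $\eps_1$ is small. Hence $a_k\le\eps_0$ for all $k$, and $a_k\to0$ uniformly. Intermediate radii are covered by \eqref{eq:mono}.
\end{proof}

The third lemma is a weak form of the estimates of Cheeger and Naber \cite{CN}, which were sharpened in \cite{NV}. In this form it follows from a familiar covering argument.

\begin{lemma}[An estimate for perimeter minimizers]\label{lem:min}
Let $\min\{n,p\}<8$. For $\theta\in(0,1]$, let $S(\theta)$ be the supremum of $\theta\int_{B_1}\kappa_A(y,\theta)^q\dd y$ over all perimeter minimizers $A$ in $B_3$. Then $S(\theta)\to0$ as $\theta\searrow0$.
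\end{lemma}

\begin{proof}
Fix $\delta\in(0,\frac12)$, with $p+\delta<8$ in case $n\ge8$. Let $A_0$ be a minimizer. By Theorem \ref{thm:massari}, its singular points in $\overline{B_1}$ are covered by finitely many balls $B_{r_i}(x_i)$ with $|x_i|\le1$, $r_i<\frac12$, and $\sum r_i^{n-p-\delta}\le\frac12$. For $n\le7$ no balls are needed. On the compact set $K:=\overline{B_1}\setminus\bigcup B_{r_i}(x_i)$ we have $t\kappa_{A_0}(\cdot,2t)\to0$ uniformly as $t\searrow0$. By \eqref{eq:usc}, there is $t>0$ such that $t\kappa_A(\cdot,t)\le\eps_0$ on $K$ for all minimizers $A$ in an $L^1$ neighborhood of $A_0$. We use Lemma \ref{lem:decay} on $K$ and rescale on each $B_{r_i}(x_i)$. For these $A$ and all $\theta\le\theta(A_0)$, this gives
\[
  \theta\int_{B_1}\kappa_A(y,\theta)^q\dd y\le C(A_0)\,\theta^{\frac12}+\sum_ir_i^{n-p}S(\theta/r_i).
\]
By Theorem \ref{thm:cpt}, finitely many such neighborhoods contain all minimizers. The quantity $S^*(\theta):=\sup_{\theta\le s\le1}s^{-\delta}S(s)$ is finite by \eqref{eq:mass}, and we obtain $S^*(\theta)\le C+\frac12S^*(\theta)$. Thus $S(\theta)\le C\theta^\delta$.
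\end{proof}

\subsection{From the curvature to the excess}

\begin{prop}[Integrability of the excess]\label{prop:direct}
Let $H\in L^p(B_{3R})$ be a curvature of $E$ in $B_{3R}$. Assume that $\min\{n,p\}<8$, or that $r\kappa(x,r)\le\eps_0$ for all $B_r(x)\subseteq B_{3R}$. Then
\[
  \X_p(E,B_R)\le C\int_{B_{3R}}|H|^p\dd x+CR^{n+1}\kappa(0,3R)^q<\infty.
\]
\end{prop}

\begin{proof}
\emph{Step 1. Averaged decay.}
We claim that there is $\theta=\theta(n,p)\in(0,1)$ such that, for $B_{4r}(x)\subseteq B_{3R}$,
\begin{equation}\label{eq:step}
  \frac\theta{|B_r|}\int_{B_r(x)}\kappa(y,\theta r)^q\dd y\le\kappa(x,4r)^q+C\Lambda(x,4r)^q.
\end{equation}
We normalize to $x=0$ and $r=1$. Suppose first that $\kappa(y,1)\le\eps_0$ for all $y\in B_1$. Then Lemma \ref{lem:decay} and \eqref{eq:mono} give
\[
  \theta\kappa(y,\theta)^q\le C\theta^{\frac12}\kappa(0,4)^q+C(\theta)\Lambda(0,4)^q,
\]
and \eqref{eq:step} holds for every sufficiently small $\theta$.

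Otherwise $\min\{n,p\}<8$ and $\kappa(0,4)\ge\eps_2:=4^{-(n+1)/2}\eps_0$. By Lemma \ref{lem:min} we can fix $\theta$ so that also $S(\theta)<|B_1|\eps_2^q$. There is then $\delta>0$ such that the left-hand side of \eqref{eq:step} is at most $\eps_2^q$ whenever $\Lambda(0,4)\le\delta$. Indeed, consider sets $E_j$ with $\Lambda_j(0,4)\to0$. By \eqref{eq:almost} and Theorem \ref{thm:cpt}, a subsequence converges to a minimizer $A$, and $\kappa_{E_j}(\cdot,\theta)\to\kappa_A(\cdot,\theta)$ a.e.\ in $B_1$. The convergence is bounded by \eqref{eq:mass}, so the integrals converge, and this gives $\delta$. Finally, if $\Lambda(0,4)>\delta$, then \eqref{eq:mono} and \eqref{eq:mass} give $\kappa(y,\theta)\le C\Lambda(0,4)$ on $B_1$. So \eqref{eq:step} holds in all cases.

\emph{Step 2. Integration.}
For $s\le R$ put $I(s):=\int_{B_{R+s}}\kappa(x,s)^q\dd x$. By \eqref{eq:mono},
\begin{equation}\label{eq:I}
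  I(s)\le CR^n(R/s)^{\frac{q(n+1)}2}\kappa(0,3R)^q,
\end{equation}
which is finite by \eqref{eq:mass}. For $r\le R/4$ we integrate \eqref{eq:step} over $x\in B_{R+4r}$ and find
\[
  \theta I(\theta r)\le I(4r)+C\int_{B_{R+4r}}\Lambda(x,4r)^q\dd x.
\]
Integration over $r\in(\tau,R/4)$ and Lemma \ref{lem:Lambda} lead to
\[
  \int_{\theta\tau}^{\theta R/4}I\dd s\le\frac14\int_{4\tau}^RI\dd s+C\int_{B_{3R}}|H|^p\dd x.
\]
On the right we absorb the part $s<\theta R/4$ and estimate the rest by \eqref{eq:I}. Letting $\tau\searrow0$, we obtain the asserted bound for $\int_0^RI\dd s\ge\X_p(E,B_R)$.
\end{proof}

\subsection{From the excess to the curvature}

\begin{prop}[Construction of a curvature]\label{prop:converse}
Let $P(E,U)$ and $\X_p(E,U)$ be finite. Then in every $W\Subset U$ the set $E$ has a curvature $H\in L^p(W)$. If $U=\R^n$, one can take $W=\R^n$ and achieve $\int|H|^p\dd x\le C\X_p(E,\R^n)$.
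\end{prop}

\begin{proof}
Put $T_\lambda:=\{(x,r):B_r(x)\subseteq U,\ \kappa(x,r)>\lambda\}$. On $T_\lambda$ we have $r^{n+1}\le P(E,U)/\lambda^2$. Choose $\lambda_0$ such that, for $\lambda>\lambda_0$, both $1/\lambda$ and all radii in $T_\lambda$ are less than $\frac1{100}\dist(W,\R^n\setminus U)$. If $U=\R^n$, take $\lambda_0=0$. All balls used below then lie compactly in $U$. In Steps 1 to 3 we prove
\begin{equation}\label{eq:K}
  P(E,W)-P(F,W)\le K(\lambda)+C\lambda|E\sd F|\qquad\text{for }\lambda>0,\ E\sd F\Subset W,
\end{equation}
where $K(\lambda):=C\lambda^2|T_{c\lambda}|$ for $\lambda>\lambda_0$ and $K(\lambda):=P(E,W)$ otherwise. For this we may assume that $\lambda>\lambda_0$, that $P(F,W)<\infty$, and, after shrinking $W$ around $E\sd F$, that $W$ is bounded.

\emph{Step 1. A covering.}
For $0<\delta<1/\lambda$ and $x\in W$ let
\[
  \rho(x):=\sup\big(\{\delta\}\cup\{r:(x,r)\in T_\lambda\}\big).
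\]
Vitali's lemma gives finitely many disjoint balls $B_{\rho_i}(x_i)$, $\rho_i=\rho(x_i)$, such that the balls $B^i:=B_{r_i}(x_i)$ with $r_i:=5\rho_i$ cover $W$. By construction,
\begin{equation}\label{eq:stop}
  \Exc(E,B_r(x_i))\le\lambda^2r^{n+1}\qquad\text{if }r\ge r_i,\ B_r(x_i)\subseteq U.
\end{equation}
If $\rho_i>\delta$, then $B_{\rho_i}(x_i)\times(2\rho_i,3\rho_i)\subseteq T_{c\lambda}$ by \eqref{eq:mono}. These sets are disjoint, and hence
\begin{equation}\label{eq:sum}
  \sum_ir_i^{n+1}\le C|T_{c\lambda}|+C\delta(\operatorname{diam}W+\delta)^n.
\end{equation}

Let $a=a(n)\in(0,1)$ be small. Call $i$ active if $\lambda r_i\le a$ and $\mu(B_{2r_i}(x_i))\ge c_1r_i^{n-1}$. From \eqref{eq:stop} and either \eqref{eq:upper} or Lemma \ref{lem:dich} we get
\begin{equation}\label{eq:inactive}
  \mu(B^i)\le C\lambda^2r_i^{n+1}\qquad\text{if $i$ is not active}.
\end{equation}
Now let $i$ be active, and suppose that $\mu(B_{2r}(x_i))\ge c_1r^{n-1}$ for some $r\in[r_i,20a/\lambda]$. For small $a$, \eqref{eq:stop} gives $C_1\Exc(E,B_{4r}(x_i))<c_1r^{n-1}$. Lemma \ref{lem:dich} then forces $\mu(B_{4r}(x_i))\ge c_1(2r)^{n-1}$. By induction,
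\begin{equation}\label{eq:lower}
  \mu(B_r(x_i))\ge cr^{n-1}\qquad\text{if $i$ is active and }2r_i\le r\le20a/\lambda.
\end{equation}

\emph{Step 2. A Lipschitz approximation of the normal.}
Let $\omega_i(r)$ be an optimal direction for $B_r(x_i)$, and put $v_i:=\omega_i(2r_i)$. Take $i$ and $r$ as in \eqref{eq:lower}, and suppose that $B_r(x_i)\subseteq B_s(x_l)$ with $r_l\le s\le2r$. Then \eqref{eq:exc}, \eqref{eq:stop}, and \eqref{eq:lower} imply $|\omega_i(r)-\omega_l(s)|\le C\lambda r$.

Let $i\ne l$ be active and $t:=|x_i-x_l|$, so that $10t\ge2\max\{r_i,r_l\}$. If $\lambda t\le a$, the last estimate, summed over dyadic radii, gives
\[
  |v_i-v_l|\le|v_i-\omega_i(10t)|+|\omega_i(10t)-\omega_l(11t)|+|\omega_l(11t)-v_l|\le C\lambda t.
\]
If $\lambda t>a$, the bound $|v_i-v_l|\le C\lambda t$ is trivial. So there is a $C\lambda$-Lipschitz map $\tilde V:\R^n\to\R^n$ with $\tilde V(x_i)=v_i$ for all active $i$. The field $V:=\tilde V/\max\{|\tilde V|,\frac12\}$ is also $C\lambda$-Lipschitz, and $|V|\le1$. Distinguishing $|\tilde V|\ge\frac12$ from $|\tilde V|<\frac12$, we see that $1-V\cdot\nu\le8|\tilde V-\nu|^2$ for every unit vector $\nu$.

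\emph{Step 3. Proof of \eqref{eq:K}.}
For active $i$, \eqref{eq:stop} and \eqref{eq:upper} give
\[
  \int_{B^i}(1-V\cdot\nu_E)\dd\mu\le C\Exc(E,B_{2r_i}(x_i))+C\lambda^2r_i^2\mu(B^i)\le C\lambda^2r_i^{n+1}.
\]
For the other $i$, the same bound follows from \eqref{eq:inactive}. By the divergence theorem and $|V|\le1$,
\begin{align*}
  P(E,W)-P(F,W)&\le\int_W(1-V\cdot\nu_E)\dd\mu+\int_W(\one_E-\one_F)\dive V\dd x\\
  &\le C\lambda^2\sum_ir_i^{n+1}+C\lambda|E\sd F|.
\end{align*}
We insert \eqref{eq:sum} and let $\delta\searrow0$.

\emph{Step 4. Duality.}
We have
\[
  M:=\int_0^\infty K(\lambda)\lambda^{p-2}\dd\lambda\le C\X_p(E,U)+C\lambda_0^{p-1}P(E,W).
\]
On the space of bounded $BV$ functions $u$ with compact support in $W$, consider the convex functional $J(u):=|D(\one_E+u)|(W)-P(E,W)$. For $0<t<1$, the set $\{\one_E+u>t\}$ differs from $E$ only inside $\{|u|\ge\min\{t,1-t\}\}$. We apply \eqref{eq:K} to these sets. With $\lambda_t:=(t/\tau)^{p'-1}$ for a parameter $\tau>0$, the coarea formula gives
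\[
  -J(u)\le2\int_0^{1/2}\Big(K(\lambda_t)+C\lambda_t|\{|u|\ge t\}|\Big)\dd t
  \le C\tau M+C\tau^{1-p'}\|u\|_{L^{p'}}^{p'}.
\]
Optimizing in $\tau$, we find $J(u)\ge-CM^{1/p}\|u\|_{L^{p'}}$. Since $J(0)=0$, the sandwich form of the Hahn--Banach theorem provides a linear functional $\ell$ with
\[
  -CM^{1/p}\|u\|_{L^{p'}}\le\ell(u)\le J(u)\qquad\text{for all }u.
\]
Hence $\ell(u)=\int Hu\dd x$ with $\|H\|_{L^p(W)}\le CM^{1/p}$. The choice $u=\one_F-\one_E$ shows that $H$ is a curvature of $E$ in $W$.
\end{proof}

\subsection{The exact regularity class}

\begin{theo}[Characterization of $L^p$ curvature by the excess]\label{thm:char}
Let $1<p<\infty$ and $\min\{n,p\}<8$.
\begin{enumerate}[label=\rm\roman*)]
\item The set $E$ has a curvature in $L^p(W)$ for every $W\Subset U$ if and only if $\X_p(E,W)<\infty$ for every $W\Subset U$.
\item If $E$ has finite perimeter in $\R^n$, then
\[
  c\,\X_p(E,\R^n)\le\inf\bigg\{\int_{\R^n}|H|^p\dd x:\ H\text{ curvature of $E$ in }\R^n\bigg\}\le C\X_p(E,\R^n).
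\]
\end{enumerate}
The ``if'' part of {\rm i)} and the upper bound in {\rm ii)} also hold when $\min\{n,p\}\ge8$.
\end{theo}

\begin{proof}
The two unrestricted assertions are Proposition \ref{prop:converse}. For the ``only if'' part, cover $\overline W$ by finitely many balls on which $\X_p$ is finite by Proposition \ref{prop:direct}. This controls all small radii, and $\kappa$ is bounded for the remaining ones. For the lower bound in ii), let $R\to\infty$ in Proposition \ref{prop:direct}. Since $q>2$,
\[
  R^{n+1}\kappa(0,3R)^q\le R^{(n+1)(1-\frac q2)}P(E,\R^n)^{\frac q2}\to0.\qedhere
\]
\end{proof}

Recall that a Lipschitz function $f$ on a ball $B'\subseteq\R^{n-1}$ belongs to $W^{2-\frac2{p+1},\,p+1}(B')$ if and only if
\begin{equation}\label{eq:gagliardo}
  \int_{B'}\int_{B'}\frac{|\nabla f(y)-\nabla f(z)|^{p+1}}{|y-z|^{n+p-2}}\dd y\dd z<\infty.
\end{equation}
The next lemma is essentially the description of this space by mean oscillations \cite{Do}.

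\begin{lemma}[The excess of a Lipschitz graph]\label{lem:graph}
Suppose that, near $x_0\in\partial E$, the set $E$ is the subgraph of a Lipschitz function $f$. Then $\X_p(E,B)<\infty$ for some ball $B$ around $x_0$ if and only if \eqref{eq:gagliardo} holds for some ball $B'$ around $\bar x_0$.
\end{lemma}

\begin{proof}
We work near $x_0$ and with small radii, and constants may depend on $L:=(1+\|\nabla f\|_\infty^2)^{1/2}$. Let $m(y,r)$ be the root mean square deviation of $\nabla f$ from its average on $B'_r(y)$. On bounded sets of slopes, the normal is a bi-Lipschitz function of the slope. Therefore
\[
  c\,m(y,r/L)\le r\kappa\big((y,f(y)),r\big)\le Cm(y,r).
\]
By \eqref{eq:mono}, we have $r\kappa(x,r)\ge c\,m(\bar x,\frac r{2L})$ if $|x_n-f(\bar x)|<\frac r2$, and $r\kappa(x,r)\le Cm(\bar x,2Lr)$ if $|x_n-f(\bar x)|<Lr$. For all other $x$ we have $\kappa(x,r)=0$. Integrating in $x_n$, we see that $\X_p$ is finite near $x_0$ if and only if
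\begin{equation}\label{eq:osc}
  \iint m(y,r)^qr^{-p}\dd r\dd y
\end{equation}
is finite near $(\bar x_0,0)$.

By Jensen's inequality, $m(y,r)^q\le Cr^{1-n}\int_{B'_r(y)}|\nabla f(z)-\nabla f(y)|^q\dd z$. Thus \eqref{eq:gagliardo} implies that \eqref{eq:osc} is finite. Conversely, put $G(y,r):=\int_0^rm(y,t)\frac{\mathrm dt}t$. Telescoping averages gives, for Lebesgue points $y$ and $z$,
\[
  |\nabla f(y)-\nabla f(z)|\le CG(y,4|y-z|)+CG(z,4|y-z|).
\]
In polar coordinates, the integral in \eqref{eq:gagliardo} is thus at most $C\iint G(y,r)^qr^{-p}\dd r\dd y$. As $p>1$, Hardy's inequality bounds this by a multiple of \eqref{eq:osc}.
\end{proof}

\begin{theo}[Massari's theorem with the exact regularity class]\label{thm:main}
Let $n\ge2$, $n<p<\infty$, and $x_0\in\partial^*E\cap U$. The following are equivalent.
\begin{enumerate}[label=\rm\roman*)]
\item In some neighborhood of $x_0$, the set $E$ has a variational mean curvature in $L^p$.
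\item In some neighborhood of $x_0$, the set $E$ is the rotated subgraph of a function $f\in W^{2-\frac2{p+1},\,p+1}$.
\end{enumerate}
In this case $f\in C^{1,\alpha_{\rm opt}}$, and even $|\nabla f(y)-\nabla f(z)|=o(|y-z|^{\alpha_{\rm opt}})$ as $|y-z|\to0$, locally uniformly.
\end{theo}

\begin{proof}
Assume i). By Lemma \ref{lem:persist}, the second alternative of Proposition \ref{prop:direct} holds on a small ball around $x_0$. So $\X_p$ is finite near $x_0$, and ii) follows from Theorem \ref{thm:massari} and Lemma \ref{lem:graph}.

Assume ii). We have $\frac{p-1}{p+1}-\frac{n-1}{p+1}=\alpha_{\rm opt}>0$. By the fractional Morrey inequality, $[\nabla f]_{C^{0,\alpha_{\rm opt}}(B')}^q$ is bounded by a fixed multiple of the integral in \eqref{eq:gagliardo}, on every ball $B'$. This integral tends to $0$ with the radius of $B'$, which proves the last assertion. In particular $f$ is locally Lipschitz, and i) follows from Lemma \ref{lem:graph} and Proposition \ref{prop:converse}.
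\end{proof}

\section{Bi-Lipschitz regularity in the critical case}

\subsection{A flattening criterion}

This subsection does not involve curvatures. We write $d_E(y):=\dist(y,E)-\dist(y,\R^n\setminus E)$ for the signed distance. A nonnegative function $w$ on the open balls of $\R^n$ is called \textbf{superadditive} if it is nondecreasing under inclusion and $w(B^1)+w(B^2)\le w(B)$ for disjoint balls $B^1,B^2\subseteq B$.

\begin{prop}[Flatness controlled by a superadditive function]\label{prop:flat}
For $\sigma>0$ and $L\ge1$ there are $\eps_*,C>0$, depending on $n,\sigma,L$, with the following property. Let $E\subseteq\R^n$, $0\in\Sigma:=\partial E$, and let $w$ be superadditive with $w^\sigma\le\eps\le\eps_*$. Suppose that for all $x\in\Sigma\cap B_8$ and $0<r\le1$ there is a unit vector $\omega$ with
\begin{equation}\label{eq:flat}
  |d_E(y)-\omega\cdot(y-x)|\le r\,w(B_{Lr}(x))^\sigma\qquad\text{for all }y\in B_{20r}(x).
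\end{equation}
Then there is a $(1+C\eps)$-bi-Lipschitz map $\Phi:B_{1/4}\to\R^n$ with $\sgn\Phi_n=\sgn d_E$.
\end{prop}

\begin{proof}
Constants depend on $n,\sigma,L$. Put $d:=d_E$, $r_k:=2^{-k}$, and $w_k(x):=w(B_{Lr_k}(x))$. Let $\beta_0(x):=\eps$, and let $\beta_k(x):=w_k(x)^\sigma\le\eps$ for $k\ge1$. We say that a map $g$ is $(\beta,k)$-close to the identity on a set if $|D^j(g-\id)|\le C\beta r_k^{1-j}$ there for $j=0,1,2$.

\emph{Step 1. Smooth approximations.}
Rotate so that $\omega=e_n$ in \eqref{eq:flat} for $x=0$ and $r=1$. Let $d_0(y):=y_n$. For $k\ge1$, let $d_k$ be the convolution of $d$ with a standard radial mollifier supported in $B_{r_k}$. Then $|d_k-d|<r_k$ on $B_{20}$. Mollification preserves affine functions. So by \eqref{eq:flat}, for $x\in\Sigma\cap B_8$ and $k\ge0$, there is an affine function $\ell$ with $|\nabla\ell|=1$ and $|\ell(x)|\le\eps r_k$ such that
\begin{equation}\label{eq:dk}
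  |D^j(d_k-\ell)|+|D^j(d_{k+1}-\ell)|\le C\beta_k(x)r_k^{1-j}\quad\text{on }B_{10r_k}(x),\quad0\le j\le3.
\end{equation}
For $k=0$ we take $\ell=d_0$.

\emph{Step 2. Passing from scale $r_{k+1}$ to scale $r_k$.}
We use Moser's deformation argument. Choose a smooth cut-off $\chi$ with $|D^j\chi|\le Cr_k^{-j}$ for $j\le2$, which equals $1$ on $B_4\cap\{|d|\le r_k\}$ and is supported in $B_5\cap\{|d|\le2r_k\}$. For $t\in[0,1]$ put
\[
  d^t:=(1-t)d_{k+1}+td_k,\qquad X^t:=-\chi\,(d_k-d_{k+1})\frac{\nabla d^t}{|\nabla d^t|^2}.
\]
By \eqref{eq:dk}, $|\nabla d^t|\ge\frac12$ on the support of $\chi$. Moreover, $|D^jX^t|\le C\beta_k(x)r_k^{1-j}$ on $B_{10r_k}(x)$ for $j\le2$ and $x\in\Sigma\cap B_8$, and these balls cover the support of $\chi$. The time-one map $g_k$ of the flow of $X^t$ is therefore a diffeomorphism which is $(\eps,k)$-close to the identity on $\R^n$ and $(\beta_k(x),k)$-close to it on $B_{9r_k}(x)$.

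A trajectory $y(t)$ starting in $B_3$ stays in $B_4$, and $\frac{\mathrm d}{\mathrm dt}d^t(y(t))=(1-\chi)(d_k-d_{k+1})$. At a zero of $d^t$ in $B_4$ we have $|d|<r_k$, so this derivative vanishes for all nearby times. Hence the sign of $d^t(y(t))$ is constant, and $\sgn(d_k\circ g_k)=\sgn d_{k+1}$ on $B_3$.

\emph{Step 3. Correction at marked points.}
Let $Y\subseteq B_3$ be a set of zeros of $d_{k+1}$ with mutual distances at least $r_k/2$. We construct a diffeomorphism $h_k$ of $\R^n$ such that:
\begin{enumerate}[label=(\alph*)]
\item $h_k$ is $(\eps,k)$-close to the identity on $\R^n$, and $(\beta_k(x),k)$-close to it on $B_{6r_k}(x)$ for every $x\in\Sigma\cap B_2$;
\item $h_k=\id$ on $\{|d|>2r_k\}$;
\item $\sgn(d_k\circ h_k)=\sgn d_{k+1}$ on $B_3$;
\item $Dh_k(z)$ is orthogonal for every $z\in Y$.
\end{enumerate}

Fix $z\in Y$, and let $\beta$ be the infimum of $\beta_k(x)$ over $x\in\Sigma\cap B_8\cap B_{7r_k}(z)$. This set is nonempty because $|d(z)|<r_k/2$. We use orthonormal coordinates centered at $g_k(z)$ in which $\nabla d_k(0)$ is a positive multiple of $e_n$. Since $d_k(0)=0$, \eqref{eq:dk} shows that the chart $\Theta(y):=(\bar y,d_k(y))$ is $(\beta,k)$-close to the identity on $B_{r_k}$. The matrix $M:=D\Theta(0)$ is diagonal.

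By the Gram--Schmidt process, $Dg_k(z)=TQ$ with $Q$ orthogonal, $T$ upper triangular, and $|T-I|\le C\beta$. Then $S:=MT^{-1}M^{-1}-I$ is upper triangular, and $|S|\le C\beta$. Fix $\psi\in C_c^\infty(B_{1/16};[0,1])$ with $\psi=1$ near $0$, and define
\[
  \Gamma(y):=y+\psi(y/r_k)Sy,\qquad c_z:=\Theta^{-1}\circ\Gamma\circ\Theta.
\]
The map $c_z$ extends by the identity outside $B_{r_k/8}(g_k(z))$ to a diffeomorphism of $\R^n$ which is $(\beta,k)$-close to the identity. As $\Gamma$ multiplies $y_n$ by a positive factor, $c_z$ preserves the sign of $d_k$. Furthermore, $Dc_z(g_k(z))=T^{-1}$.

The balls $B_{r_k/8}(g_k(z))$, $z\in Y$, are disjoint and lie in $\{|d|<r_k\}$. We let $h_k$ be $g_k$ followed by all the maps $c_z$. Then (a)--(d) hold.

\emph{Step 4. Choice of the marked points.}
Fix $N\ge2$. We claim that for $1\le k<N$ there is a set $Z_k\subseteq\Sigma\cap B_2$ with mutual distances at least $r_k$ such that, for $x\in\Sigma\cap B_2$ and $k\le j\le N$,
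\begin{equation}\label{eq:heavy}
  w_j(x)>\tfrac12w_{k-1}(x)\quad\Longrightarrow\quad\dist(x,Z_k)\le\min\{r_k,2Lr_j\}.
\end{equation}
Call $x$ a candidate if the premise holds for some $j\in\{k,\dots,N\}$, and let $J(x)$ be the largest such $j$. Choose candidates one after another, each time maximizing $J$ among those at distance at least $r_k$ from the ones already chosen. This stops after finitely many steps and defines $Z_k$.

Let $x$ and $j$ satisfy the premise, and let $z$ be the first chosen point with $|x-z|<r_k$. Then $J(z)\ge J(x)\ge j$, and so
\[
  w_j(x)+w_j(z)>\tfrac12\big(w_{k-1}(x)+w_{k-1}(z)\big)\ge\min\{w_{k-1}(x),w_{k-1}(z)\}.
\]
The balls $B_{Lr_j}(x)$ and $B_{Lr_j}(z)$ both lie in $B_{Lr_{k-1}}(x)\cap B_{Lr_{k-1}}(z)$. By superadditivity they cannot be disjoint. This proves \eqref{eq:heavy}. We also put $Z_0:=\emptyset$.

\emph{Step 5. Composition, from fine to coarse scales.}
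By \eqref{eq:dk}, for each $z\in\Sigma\cap B_2$ there is a zero $z^*$ of $d_N$ with $|z^*-z|\le C\eps r_N$. Let $F_N:=\id$. For $k=N-1,\dots,0$, let $h_k$ be given by Step 3 with
\[
  Y:=\{F_{k+1}(z^*):z\in Z_k\},\qquad\text{and put}\quad F_k:=h_k\circ F_{k+1}.
\]
Inductively, (a) and (c) give
\begin{equation}\label{eq:Fk}
  |F_k-\id|\le C\eps\sum_{j\ge k}r_j=2C\eps r_k,\qquad\sgn(d_k\circ F_k)=\sgn d_N\ \text{ on }B_{5/2}.
\end{equation}
For small $\eps_*$ this shows that $Y$ is admissible at each stage. We may also assume that all $h_k$ are $\frac32$-Lipschitz.

\emph{Step 6. The distortion is summable.}
Fix $y\in B_1$ and a nearest point $x\in\Sigma$, so that $x\in B_2$. Put $y_k:=F_k(y)$ and $\delta_k:=\dist(Dh_k(y_{k+1}),O(n))$. We claim that
\begin{equation}\label{eq:distortion}
  \sum_{k=0}^{N-1}\delta_k\le C\eps.
\end{equation}
If $|x-y|>3r_k$, then $\delta_k=0$ by (b) and \eqref{eq:Fk}. Otherwise $y_{k+1}\in B_{4r_k}(x)$, and $\delta_k\le C\beta_k(x)$ by (a). Apart from $\delta_0\le C\eps$, we thus need only consider the sets
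\[
  I_i:=\big\{1\le k<N:\ |x-y|\le3r_k,\ \ 2^{-i-1}<\eps^{-1/\sigma}w_k(x)\le2^{-i}\big\},\qquad i\ge0.
\]
Since $w_k(x)$ is nonincreasing in $k$, a nonempty $I_i$ is an interval $\{a,\dots,b\}$. On it we have $\beta_k(x)\le2^{-i\sigma}\eps$.

Let $a<k<b$. Then $w_b(x)>\frac12w_{k-1}(x)$, and \eqref{eq:heavy} provides $z\in Z_k$ with $|x-z|\le\min\{r_k,2Lr_b\}$. From $|x-y|\le3r_b$ and \eqref{eq:Fk} we get $|F_b(z^*)-y_b|\le Cr_b$. Applying $h_{b-1},\dots,h_{k+1}$, we find
\[
  |F_{k+1}(z^*)-y_{k+1}|\le C(\tfrac32)^{b-k}r_b=C(\tfrac34)^{b-k}r_k.
\]
Both points lie in $B_{6r_k}(x)$, where $|D^2h_k|\le C\beta_k(x)/r_k$, and $Dh_k$ is orthogonal at the first one. Therefore
\[
  \delta_k\le C(\tfrac34)^{b-k}2^{-i\sigma}\eps.
\]
Adding the two endpoints, we obtain $\sum_{k\in I_i}\delta_k\le C2^{-i\sigma}\eps$, however long $I_i$ is. Summation over $i$ proves \eqref{eq:distortion}.

\emph{Step 7. Passage to the limit.}
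By the chain rule and \eqref{eq:distortion}, both $DF_0$ and $(DF_0)^{-1}$ have operator norm at most $1+C\eps$ on $B_1$. The map $F_0$ is a diffeomorphism of $\R^n$, and \eqref{eq:Fk} gives $F_0(B_{1/4})\subseteq B_{1/2}\subseteq F_0(B_1)$. Since balls are convex, $F_0$ is $(1+C\eps)$-bi-Lipschitz on $B_{1/4}$, with $C$ independent of $N$.

Along a subsequence $N\to\infty$, these maps converge uniformly to a $(1+C\eps)$-bi-Lipschitz map $\Phi$. We now use \eqref{eq:Fk} with $k=0$. As $z^*\to z$, we get $\Phi_n=0$ on $\Sigma\cap B_{1/4}$. As $d_N\to d$, we get $\pm\Phi_n\ge0$ where $\pm d>0$. These inequalities are strict, because $\Phi$ is open by invariance of domain.
\end{proof}

\subsection{De Giorgi's conjecture}

\begin{theo}[Bi-Lipschitz regularity for curvature in $L^n$]\label{thm:DG}
Let $n\ge2$, and let $E$ have a variational mean curvature $H\in L^n(U)$ in $U$.
\begin{enumerate}[label=\rm\roman*)]
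\item For every $x_0\in\Reg E$ and $\eta>0$, there are a ball $B$ centered at $x_0$ and a $(1+\eta)$-bi-Lipschitz map $\Phi$ of $B$ onto an open subset of $\R^n$ such that
\[
  B\cap\partial E=\{\Phi_n=0\},\qquad B\cap\operatorname{int}E=\{\Phi_n<0\}.
\]
\item The set $(\partial E\cap U)\setminus\Reg E$ is relatively closed in $U$. It is empty if $n\le7$, and it is $\mathcal H^t$-null for all $t>n-8$ if $n\ge8$.
\end{enumerate}
\end{theo}

The new assertion is i). The bound on the singular set is due to Ambrosio and Paolini \cite{AP}, and we recall the argument at the end of the proof.

\begin{proof}
\emph{Step 1. Normalization and density bounds.}
By Lemma \ref{lem:persist} and Proposition \ref{prop:direct} with $p=n$, $\X_n$ is finite on a ball around $x_0$. Both $\X_n$ and the $L^n$ norm of the curvature are invariant under dilations. We may thus assume that $x_0=0$, that $B_{700}\subseteq U$, and that $\X_n(E,B_{700})$ and $\|H\|_{L^n(B_{700})}$ are as small as we wish. For $x\in\partial E$ and $B_r(x)\subseteq B_{700}$ we then have the usual bounds
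\begin{equation}\label{eq:density}
  \mu(B_r(x))\le Cr^{n-1},\qquad c_0\le\frac{|E\cap B_r(x)|}{|B_r|}\le1-c_0,
\end{equation}
with $c_0=c_0(n)>0$. Indeed, the first follows from \eqref{eq:mass}. For $v(t):=|E\cap B_t(x)|>0$, comparison with $E\setminus B_t(x)$ and the isoperimetric inequality give $cv^{\frac{n-1}n}\le2v'+\|H\|_{L^n(B_{700})}v^{\frac{n-1}n}$. So $(v^{1/n})'\ge c$, and the same holds for the complement.

\emph{Step 2. A height bound.}
Let $x\in\partial E$ and $B_{8r}(x)\subseteq B_{700}$. We claim that, for some unit vector $\omega$,
\begin{equation}\label{eq:height}
  |d_E(y)-\omega\cdot(y-x)|\le Cr\big(r\kappa(x,8r)\big)^{\frac1n}\qquad\text{for all }y\in B_r(x).
\end{equation}
Rescale to $x=0$ and $r=1$, and let $e_n$ be an optimal direction for $B_8$. We may assume that $\kappa:=\kappa(0,8)$ is small, since the left-hand side is at most $2$. For $0<t<1$, the Lipschitz function $u(y):=|E\cap B_t(y)|/|B_t|$ has gradient $-|B_t|^{-1}\int_{B_t(y)}\nu_E\dd\mu$ a.e.\ in $B_5$. For unit vectors $\xi$ with $\xi_n\ge0$, it follows that
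\[
  \partial_\xi u\le Ct^{-n}\int_{B_8}|\nu_E-e_n|\dd\mu\le Ct^{-n}\kappa.
\]
Let $t>C_3\kappa^{1/n}$ with $C_3$ large. Then $u(b)\le u(a)+c_0/2$ for all $a,b\in B_5$ with $b_n\ge a_n$.

Take $z\in\partial E\cap B_3$. By \eqref{eq:density}, $u(0)$ and $u(z)$ lie in $[c_0,1-c_0]$. Hence $c_0/2\le u\le1-c_0/2$ in the part of $B_5$ between the heights $0$ and $z_n$. On the other hand, $\|u-\one_E\|_{L^1(B_5)}\le t\mu(B_8)\le Ct$. Thus $|z_n|\le Ct$. Consequently, the two components of $B_3\cap\{|y_n|>Ct\}$ do not meet $\partial E$. For small $t$, \eqref{eq:density} shows that one lies in $E$ and the other in its complement. This gives $|d_E(y)-\omega\cdot y|\le Ct$ on $B_1$ with $\omega=e_n$ or $\omega=-e_n$. Letting $t\searrow C_3\kappa^{1/n}$ proves \eqref{eq:height}.

\emph{Step 3. Proof of {\rm i)}.}
For $p=n$, \eqref{eq:point} reads $(r\kappa(x,r))^{n+1}\le C\X_n(E,B_{4r}(x))$. Therefore \eqref{eq:height}, used with radius $20r$, gives \eqref{eq:flat} with
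\[
  w(B):=C\,\X_n(E,B\cap B_{700}),\qquad\sigma:=\frac1{n(n+1)},\qquad L:=640.
\]
The function $w$ is superadditive, since disjoint balls correspond to disjoint domains of integration in the definition of $\X_n$. It is as small as we wish by Step 1. Proposition \ref{prop:flat} now proves i).

\emph{Step 4. Proof of {\rm ii)}.}
Closedness is part of Lemma \ref{lem:persist}. Let $x\in U$ and $s_j\searrow0$. The curvatures of $E_j:=(E-x)/s_j$ tend to $0$ in $L^n_{\rm loc}$. By Theorem \ref{thm:cpt}, a subsequence converges to a perimeter minimizer $A$ in $\R^n$. By \eqref{eq:usc} and Lemma \ref{lem:persist}, every limit of non-regular boundary points of the $E_j$ lies in $\partial A\setminus\partial^*A$. For $n\le7$ this set is empty, so all boundary points of $E$ in $U$ are regular.

For $n\ge8$ we use Federer's argument \cite[Chapter 11]{Gi}. If the non-regular set had positive $\mathcal H^t$ measure, we could blow up at a point where it has positive upper $\mathcal H^t_\infty$ density, along radii realizing this density. This would give $\mathcal H^t(\partial A\setminus\partial^*A)>0$, and so $t\le n-8$ by Theorem \ref{thm:massari}.
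\end{proof}

\section{Remarks on sharpness}

\begin{rem}[The H\"older scale]\label{rem:holder}
For $0<\alpha<1$, every $C^{1,\alpha}$ function satisfies \eqref{eq:gagliardo} if $\alpha>\frac{p-1}{p+1}$. By Lemma \ref{lem:graph} and Proposition \ref{prop:converse}, every $C^{1,\alpha}$ subgraph therefore has, locally, a curvature in $L^p$ for each $p<\frac{1+\alpha}{1-\alpha}$. As is well known, primitives of Weierstrass functions of one variable show that \eqref{eq:gagliardo} can fail for $\alpha=\frac{p-1}{p+1}$. For $p>n$ this exponent exceeds $\alpha_{\rm opt}$. So Theorem \ref{thm:main} rules out boundaries which are smoother, on the H\"older scale, than \cite{SS1,SS2} require. It also rules out the borderline graph $x_n=|\bar x|^{1+\alpha_{\rm opt}}$ in every dimension; for $n=2$ compare the final remark of \cite{SS1}.
\end{rem}

\begin{rem}[The threshold $8$]
Let $n\ge8$ and $p\ge8$, and let $E$ be the product of the Simons cone in $\R^8$ with $\R^{n-8}$. This is a perimeter minimizer \cite[Chapter 16]{Gi}. By scaling and \eqref{eq:mono}, $\kappa(x,r)\ge c/r$ whenever $x$ is within distance $r/2$ of $\{0\}\times\R^{n-8}$. Hence $\X_p(E,B_1)\ge c\int_0^{1/4}r^{7-p}\dd r=\infty$. Thus Theorem \ref{thm:char}~i) holds exactly when $\min\{n,p\}<8$.
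\end{rem}

\begin{rem}[The critical case]\label{rem:critical}
The spiral of \cite{GMT} shows that the charts in Theorem \ref{thm:DG} cannot in general be replaced by $C^1$ charts or by Lipschitz graphs. Moreover, the flatness need not be square summable. For $f(y)=|y|\,\big|\log|y|\big|^{-1/2}$ near $0$ and $p=n$, the integral \eqref{eq:osc} is bounded by a multiple of $\sum_kk^{-(n+1)/2}<\infty$. So the subgraph of $f$ has a curvature in $L^n$ near $0$, while its flatness at $0$ on the scale $2^{-k}$ is comparable to $k^{-1/2}$.
\end{rem}

\end{document}
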